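\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bR}{\boldsymbol{R}}
\newcommand{\bH}{\boldsymbol{H}}
\let\wh\widehat

\newtheorem{theo}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}

\begin{document}

\title{On the Hodge numbers of derived equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Derived equivalent smooth complex projective varieties are conjectured to have the same Hodge numbers. We prove this in every dimension for varieties of maximal Albanese dimension. More generally, we prove it when the canonical or anticanonical bundle is big on the general Albanese fibre, when the general Iitaka fibre is birational to an abelian variety, and for equivalences relative to an arbitrary fibration in abelian varieties.
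\end{abstract}
\maketitle

\section*{Introduction}

\subsection{}
Let $X$ and $Y$ be connected smooth projective varieties over $\CC$ whose bounded derived categories of coherent sheaves are equivalent. A conjecture going back to Kontsevich, also implied by Orlov's conjecture on motives \cite{Orlov05}, predicts that $h^{i,j}(X)=h^{i,j}(Y)$ for all $i,j$. The invariance of Hochschild homology only gives that of the sums $\sum_{i-j=k}h^{i,j}$.

If $X$ is of general type, then $X$ and $Y$ are $K$-equivalent by Kawamata \cite{Kawamata02}, and the conjecture follows by motivic or $p$-adic integration \cite{Batyrev99,Ito03,Wang02}. Popa and Schnell \cite{PS11} proved the invariance of $h^{0,1}$, and hence the conjecture in dimension at most three. Abuaf \cite{Abuaf17} obtained results on fourfolds, and Taelman \cite{Taelman23} treated hyperk\"ahler varieties. The analogous statement in positive characteristic is false \cite{AB23}.

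\subsection{}
Much of the work in arbitrary dimension concerns the Albanese map $\alb:X\rightarrow\Alb X$. Recall that $X$ has \emph{maximal Albanese dimension} if this map is generically finite onto its image. In that case Caucci and Pareschi \cite{CP19} proved the invariance of the numbers $h^{0,j}$. Caucci, Lombardi and Pareschi \cite{CLP23} then compared the canonical models relative to the Albanese maps in a variant of the Grothendieck ring of varieties. This controls all Hodge numbers when the varieties coincide with these models, but it does not see the subvarieties that the models contract.

We say that a divisor $D$ is \emph{big on the general Albanese fibre} if $D+\alb^*L$ is big for some divisor $L$ on $\Alb X$.

\begin{theo}\label{thmA}
Let $X$ and $Y$ be derived equivalent smooth complex projective varieties. Assume that one of the following conditions holds:
\begin{enumerate}
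\item $K_X$ or $-K_X$ is big on the general Albanese fibre;
\item $\kappa(X)\geq0$, and the general fibre of the Iitaka fibration of $X$ is birational to an abelian variety.
\end{enumerate}
Then $h^{i,j}(X)=h^{i,j}(Y)$ for all $i,j$.
\end{theo}

\subsection{}
If $\alb$ is generically finite onto its image, the pull-back of an ample divisor is big, so the first condition holds.

\begin{cor}
All Hodge numbers of a smooth complex projective variety of maximal Albanese dimension are derived invariants.
\end{cor}

Here $X$ and $Y$ need not be birational, as the example of an abelian variety and its dual shows. The argument used for varieties of general type therefore does not apply.

\subsection{}\label{numnot}
Fix an equivalence $\Phi:D^b(X)\rightarrow D^b(Y)$. Let $P\in D^b(X\times Y)$ be its Fourier--Mukai kernel and $Z$ the support of $P$. Write $Z_x\subset Y$ and $Z^y\subset X$ for the fibres of $Z$ over $x\in X$ and $y\in Y$. Two points of $X$ lie in the same \emph{class} if they are joined by a connected finite chain of sets $Z^y$.

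The classes of general points are the fibres of a smooth projective morphism defined on a dense open subset of $X$ (see \S\ref{numfib}). We call $\Phi$ \emph{of abelian type} if these fibres are abelian varieties, possibly of dimension zero. Theorem \ref{thmA} will be deduced from the next statement.

\begin{theo}\label{thmB}
If $\Phi$ is of abelian type, then $h^{i,j}(X)=h^{i,j}(Y)$ for all $i,j$. If moreover $a:X\rightarrow T$ and $b:Y\rightarrow T$ are morphisms to a projective variety such that $a(x)=b(y)$ for all $(x,y)\in Z$, then
$$
\bR a_*\CC_X\simeq\bR b_*\CC_Y.
$$
\end{theo}

\subsection{}\label{numcorfib}
This covers all relative Fourier--Mukai transforms along abelian fibrations. No assumption is needed on sections, on singular fibres or on the canonical bundle.

\begin{cor}
Let $a:X\rightarrow T$ and $b:Y\rightarrow T$ be surjective morphisms to a projective variety, with $a(x)=b(y)$ on $Z$. If the general fibre of $a$ is an abelian variety, then $X$ and $Y$ have the same Hodge numbers, and $\bR a_*\CC_X\simeq\bR b_*\CC_Y$.
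\end{cor}

\subsection{}\label{numcorLG}
Take $T=\PP^1$ in theorem \ref{thmB}, with $a$ and $b$ nonconstant. Let $f:X_0\rightarrow\CC$ and $g:Y_0\rightarrow\CC$ be their restrictions over the affine line.

\begin{cor}
For every $i$, the $i$-th hypercohomology spaces of the four complexes
$$
(\Omega^\bullet_{X_0},d-df\wedge),\quad(\Omega^\bullet_{X_0},df\wedge),\quad(\Omega^\bullet_{Y_0},d-dg\wedge),\quad(\Omega^\bullet_{Y_0},dg\wedge)
$$
have equal dimensions.
\end{cor}

The last two corollaries are proved in \S\ref{numcors}.

\subsection{}
To prove theorem \ref{thmB} we count points by $p$-adic integration, following Batyrev \cite{Batyrev99}. The idea of comparing two abelian fibrations fibre by fibre, using Tate duality, is due to Groechenig, Wyss and Ziegler \cite{GWZ20}, who applied it to dual Hitchin systems. In our setting two further facts have to be extracted from the equivalence. First, the natural measures of $X$ and $Y$ match along the fibrations (\S\ref{numforms}). Second, two derived equivalent torsors under abelian varieties over a $p$-adic field are either both trivial or both nontrivial (\S\ref{numlocal}).

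We do not prove the conjecture for all varieties. What remains is discussed in \S\ref{numleft}.

\section{Proof of theorem \protect\ref{thmA}}

The notation is that of \S\ref{numnot}, and $\pi_X,\pi_Y$ are the projections of $X\times Y$. We show that $\Phi$ is of abelian type under either assumption of theorem \ref{thmA}. The first case follows from a more precise statement, which will also be used in \S\ref{numkernel}.

\begin{prop}
Assume that $K_X$ or $-K_X$ is big on the general Albanese fibre. Let $x\in X$ be general and let $F$ be its class. Then $F$ and $Z_x$ are abelian varieties, and $Z\cap(F\times Y)=F\times Z_x$.
\end{prop}

\subsection{The support of the kernel}\label{numsupp}
We use the following standard facts \cite[Chapters 5 and 6]{Huybrechts06}. The varieties $X$ and $Y$ have the same dimension $n$. The complex $P$ also defines an equivalence $D^b(Y)\rightarrow D^b(X)$, and the kernel of $\Phi^{-1}$ has support $Z$. All the sets $Z_x$ and $Z^y$ are nonempty and connected. Since the two adjoints of $\Phi$ agree, there is an isomorphism
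$$
\theta:P\otimes\pi_X^*\omega_X\xrightarrow{\ \sim\ }P\otimes\pi_Y^*\omega_Y.
$$

We will \emph{take determinants} in the following way, as in \cite{Kawamata02}. Let $W$ be an irreducible normal variety mapping to $Z$. Choose a cohomology sheaf of $P$ whose support contains the image of $W$. Its pull-back to $W$ has generic rank $r>0$. If $\cL$ and $\cL'$ are line bundles on $X\times Y$, an isomorphism $P\otimes\cL\simeq P\otimes\cL'$ gives, by the determinant of this sheaf, an isomorphism $\cL^{\otimes r}\simeq\cL'^{\otimes r}$ on the smooth locus of $W$. It extends to $W$ by normality. Applied to $\theta$, this gives
\begin{equation}\label{eqK}
K_X\cdot\Gamma=0\quad\text{for every curve }\Gamma\subset Z^y.
\end{equation}

The second part of the next lemma is due to Toda \cite{Toda06}.

\begin{lem}\mbox{}
\begin{enumerate}
\item Let $U\subset X$ be open, let $L$ be a line bundle on $U$, and put $P_U=P|_{U\times Y}$. Then $\Ext^i(P_U,P_U\otimes\pi_X^*L)$ vanishes for $i<0$. For $i=0$ it equals $H^0(U,L)$, acting by multiplication.
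\item For $m\in\ZZ$, the zero set of any section of $\omega_X^{\otimes m}$ is a union of classes.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel $P$ defines an equivalence $D^b(U\times X)\rightarrow D^b(U\times Y)$ which is linear over $U$ and sends the structure sheaf of the diagonal to $P_U$. This gives the first assertion.

Apply it to both $X$ and $Y$, and identify $P\otimes\pi_X^*\omega_X^{\otimes m}$ with $P\otimes\pi_Y^*\omega_Y^{\otimes m}$ by means of $\theta$. Multiplication by a section $e$ of $\omega_X^{\otimes m}$ then becomes multiplication by a section $e'$ of $\omega_Y^{\otimes m}$. At a point $(x,y)\in Z$ the derived fibre of $P$ is nonzero, so $e(x)=0$ if and only if $e'(y)=0$. Thus $e$ vanishes either everywhere or nowhere on each $Z^y$.
\end{proof}

\subsection{The fibration by classes}\label{numfib}
We use Campana's quotient theorem \cite{Campana81}, in the form of \cite[Theorem IV.4.16]{Kollar96}. Let $X$ be a normal projective variety, and let $Z\rightarrow X$ and $Z\rightarrow Y$ be surjective morphisms of projective schemes, the second one with connected fibres. Consider the equivalence relation on $X$ generated by the images of these fibres. The theorem provides a dense open subset $U\subset X$ and a proper surjective morphism $u:U\rightarrow S$ whose fibres are equivalence classes.

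In our situation, let $V=\pi_Y(Z\cap(U\times Y))$. Since $U$ is a union of classes, $V$ is the complement of the closed set $\pi_Y(Z\cap((X\smallsetminus U)\times Y))$, and
$$
Z_U:=Z\cap(U\times Y)=Z\cap(X\times V).
$$
For $y\in V$ the set $Z^y$ lies in one fibre of $u$. Hence the image of $Z_U$ in $V\times S$ is proper and bijective over the normal variety $V$, and so it is the graph of a morphism $v:V\rightarrow S$. The morphism $Z_U\rightarrow S$ is proper with connected fibres and $Z_U\rightarrow V$ is onto. Therefore $v$ is also proper with connected fibres. By construction $Z_U\subset U\times_SV$ as sets.

We may replace $S$ by any dense open subset. In particular we assume that $S$ is smooth and affine, and that $u$ and $v$ are smooth and projective. Then $\cO(U)=\cO(S)=\cO(V)$, and $\omega_F\simeq\omega_X|_F$ for every fibre $F$ of $u$. If one fibre of $u$ is an abelian variety, all of them are \cite[Theorem 6.14]{MFK94}.

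\begin{lem}
Let $F$ be a connected smooth projective variety with torsion canonical bundle. If $F$ has a rational map to an abelian variety which is generically finite onto its image, then $F$ is an abelian variety.
\end{lem}

\begin{proof}
The rational map is a morphism, and some wedge product of $\dim F$ pulled-back $1$-forms is nonzero. A nonzero section of a torsion line bundle vanishes nowhere. So $\Omega^1_F$ is trivial, and $F$ is an abelian variety.
\end{proof}

\subsection{Proof of theorem \protect\ref{thmA}}
By theorem \ref{thmB} it suffices to show that $\Phi$ is of abelian type. In case (1) this is contained in the proposition.

In case (2), choose $m>0$ such that $|mK_X|$ defines a birational model of the Iitaka fibration. By the lemma of \S\ref{numsupp}, the base locus is a union of classes. We may therefore shrink $S$ so that $U$ avoids it. On a fibre $F$ of $u$, each section of $\omega_X^{\otimes m}$ vanishes everywhere or nowhere. Hence $\omega_F$ is torsion, and the pluricanonical map contracts $F$.

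A general fibre $G$ of the pluricanonical map on $U$ is thus a union of fibres of $u$. By assumption, a dense open subset of $G$ embeds in an abelian variety. Some fibre of $u$ meets this open subset, and it is an abelian variety by the lemma of \S\ref{numfib}. Hence $\Phi$ is of abelian type.\qed

\subsection{Proof of the proposition}\label{numrouq}
By Rouquier \cite[Th\'eor\`eme 4.18]{Rouquier11}, conjugation by $\Phi$ induces an isomorphism of algebraic groups
$$
\rho:\Aut^0X\times\Pic^0X\xrightarrow{\ \sim\ }\Aut^0Y\times\Pic^0Y.
$$
In terms of kernels \cite[Lemma 3.1]{PS11}, one has $\rho(\gamma,\alpha)=(\delta,\beta)$ if and only if
\begin{equation}\label{eqR}
\pi_X^*\alpha\otimes(\gamma\times\id)^*P\simeq\pi_Y^*\beta\otimes(\id\times\delta)_*P.
\end{equation}
As in \cite{PS11}, let $A\subset\Aut^0X$ be the projection of $\rho^{-1}(\Pic^0Y)$, and let $B\subset\Aut^0Y$ be the projection of $\rho(\Pic^0X)$. These are abelian varieties, and \eqref{eqR} shows that $Z$ is stable under $A\times B$.

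By the theorem of Nishi and Matsumura (see \cite[\S2]{PS11}), the kernel of $\Aut^0X\rightarrow\Alb X$ is affine. Hence $A\rightarrow\Alb X$ has finite kernel, and all $A$-orbits are abelian varieties of dimension $\dim A$. The same holds for $B$.

Let $C$ be the identity component of the kernel of $\Pic^0X\rightarrow B$. Dualizing the inclusion of $C$ gives a surjection $\Alb X\rightarrow\wh C$ whose kernel has dimension $\dim B$. We claim that the composite $X\rightarrow\wh C$ contracts every $Z^y$.

Indeed, let $\Gamma$ be the normalization of an irreducible curve in $Z^y$. For $\alpha\in C$, relation \eqref{eqR} reads $\pi_X^*\alpha\otimes P\simeq\pi_Y^*\beta\otimes P$. Taking determinants on $\Gamma\times\{y\}$, we find that $C\rightarrow\Pic^0\Gamma$ is killed by a positive integer. This homomorphism is therefore zero, and by duality $\Gamma\rightarrow\wh C$ is constant. The claim follows because $Z^y$ is connected and projective.

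Since $Z^y$ is stable under $A$, the image of $A$ in $\Alb X$ lies in the kernel of $\Alb X\rightarrow\wh C$. Thus $\dim A\leq\dim B$. Bigness has not been used so far, so by symmetry $\dim A=\dim B$. Call this number $d$. By the claim, $\dim\alb(Z^y)\leq d$ for all $y$.

Now write $m(\pm K_X+\alb^*L)\sim H+E$, with $m>0$, $H$ ample and $E$ effective. Every irreducible curve which is contracted by $\alb$ and has degree zero on $K_X$ lies in $E$. This family of curves is stable under $A$, so none of them meets the $A$-stable open set $X^\circ=A\cdot(X\smallsetminus E)$.

Let $G$ be an irreducible component of some $Z^y$, and suppose that $G$ contains a point $x\in X^\circ$. If $\dim G>d$, the fibre of $\alb|_G$ through $x$ contains a curve through $x$. By \eqref{eqK} this is impossible. As $G$ is stable under $A$, we get $G=A\cdot x\subset X^\circ$. Any other component meeting $G$ would be an orbit for the same reason, hence equal to $G$. Since $Z^y$ is connected, we conclude that
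$$
Z^y=A\cdot x\qquad\text{for all }x\in X^\circ\text{ and }y\in Z_x.
$$
In particular the class of $x\in X^\circ$ is the abelian variety $F=A\cdot x$. The stability of $Z$ under $A$ gives $Z\cap(F\times Y)=F\times Z_x$.

It also follows that $Z\cap(X^\circ\times Y)$ has dimension at most $n+d$. For general $x$, the set $Z_x$ is then connected, of dimension at most $d$, and a union of $B$-orbits of dimension $d$. So it is a single orbit, hence an abelian variety.\qed

\section{Proof of theorem \protect\ref{thmB}}

We assume that $\Phi$ is of abelian type and use the morphisms $u:U\rightarrow S$ and $v:V\rightarrow S$ of \S\ref{numfib}. Note that Rouquier's isomorphism exists over any field of characteristic zero over which the kernel is defined. Indeed, it is characterized by \eqref{eqR} over an algebraic closure, and so it commutes with the Galois action.

\subsection{The relative kernel}\label{numkernel}
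Let $j:U\times_SV\hookrightarrow U\times V$ be the inclusion. Descent of kernels to fibre products has been studied by Lieblich and Olsson \cite{LO22}. We include a proof of the case that we need.

\begin{lem}
There is a perfect complex $Q$ on $U\times_SV$ with $j_*Q\simeq P|_{U\times V}$. It has an inverse for convolution over $S$. Moreover the fibres of $v$ are abelian varieties, and $Z_U=U\times_SV$.
\end{lem}

\begin{proof}
The support of $P_U$ lies in $U\times V$. By the lemma of \S\ref{numsupp}, the complex $P|_{U\times V}$ therefore has no negative self-extensions, and its endomorphism ring is $\cO(S)$, acting through $u$. For $e\in\cO(S)$, multiplication by $v^*e$ is thus multiplication by $u^*e'$ for some $e'\in\cO(S)$. Restricting to the points of $Z_U$ gives $e'=e$. So the action of $\Lambda=\cO(S\times S)$ is given by restriction to the diagonal, $\Lambda\rightarrow\cO(S)$.

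Represent $P|_{U\times V}$ by a bounded below complex $I$ of injective modules, and put $D=\tau_{\leq0}\Hom^\bullet(I,I)$. Then $D\rightarrow\cO(S)$ is a quasi-isomorphism of dg $\Lambda$-algebras. Since $U\times V$ is flat over $S\times S$, the morphism
$$
\cO_{U\times V}\otimes_\Lambda D\longrightarrow j_*\cO_{U\times_SV}
$$
is a quasi-isomorphism of sheaves of dg algebras. The complex $I$ is a dg module over the source. Derived extension of scalars gives $Q$ with $j_*Q\simeq I$. It has bounded coherent cohomology on a smooth variety, so it is perfect.

The kernel of $\Phi^{-1}$ gives a complex $Q'$ in the same way. By flatness of $u$ and $v$, the direct image in $U\times U$ of the relative convolution of $Q$ and $Q'$ is the convolution of the original kernels, which is the structure sheaf of the diagonal. Direct image by a closed immersion is exact and fully faithful on sheaves. Hence the relative convolution is itself the structure sheaf of the diagonal. The same holds in the other order.

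These identities are preserved by base change. So for $s\in S(\CC)$ the complex $Q_s$ defines an equivalence $D^b(U_s)\simeq D^b(V_s)$, with support $Z\cap(U_s\times V_s)$. The abelian variety $U_s$ satisfies the hypothesis of the proposition and consists of a single class. The proposition then shows that $V_s$ is an abelian variety and that the support is $U_s\times V_s$.
\end{proof}

\subsection{Volume forms}\label{numforms}
After shrinking $S$, the varieties $U$ and $V$ are torsors under abelian schemes over $S$, which we now denote by $A$ and $B$. Rouquier's isomorphism at the generic point spreads out to an isomorphism
$$
\rho:A\times_S\wh A\xrightarrow{\ \sim\ }B\times_S\wh B.
$$
By Poincar\'e reducibility the generic fibres of $A$ and $B$ are isogenous. Shrinking again, we choose an isogeny $\psi:A\rightarrow B$, polarizations $\lambda_A:A\rightarrow\wh A$ and $\lambda_B:B\rightarrow\wh B$, and a generator $\sigma$ of $\omega_S$. We also choose nowhere vanishing invariant relative forms of top degree on the four abelian schemes, such that
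$$
\eta_A=\psi^*\eta_B,\qquad\eta_A=\lambda_A^*\eta_{\wh A},\qquad\eta_B=\lambda_B^*\eta_{\wh B}.
$$
There is a unit $c$ on $S$ with
\begin{equation}\label{eqc}
\rho^*(\eta_B\wedge\eta_{\wh B})=c\,\eta_A\wedge\eta_{\wh A}.
\end{equation}
It is the determinant, on the Lie algebra, of
$$
(\psi\times\lambda_B\psi)^{-1}\circ\rho\circ(\id\times\lambda_A)\in\End(A\times_SA)\otimes\QQ.
$$
This algebra has finite dimension over $\QQ$. Hence $c$ is algebraic over $\QQ$, and so it is a constant.

The forms $\eta_A$ and $\eta_B$ define relative forms on the torsors. We obtain generators
$$
\nu_U=\eta_A\wedge u^*\sigma\ \text{ of }\omega_U,\qquad\nu_V=\eta_B\wedge v^*\sigma\ \text{ of }\omega_V.
$$
Let $W$ be the normalization of the closure of $U\times_SV$ in $X\times Y$. It is an irreducible projective variety which contains $U\times_SV$ as an open subset.

\begin{lem}
For some $r>0$ there is an isomorphism $\vartheta:\pi_X^*\omega_X^{\otimes r}\rightarrow\pi_Y^*\omega_Y^{\otimes r}$ of line bundles on $W$ such that $\vartheta(\nu_U^{\otimes r})=\nu_V^{\otimes r}$.
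\end{lem}

\begin{proof}
In the trivializations $\nu_U$ and $\nu_V$, the isomorphism $\theta$ becomes an automorphism of $P|_{U\times V}$. It is therefore multiplication by a unit $\varphi\in\cO(S)$. By \S\ref{numkernel}, $W$ maps to $Z$. Taking determinants gives an isomorphism $\vartheta$ on $W$ with $\vartheta(\nu_U^{\otimes r})=\varphi^r\nu_V^{\otimes r}$. It suffices to show that $\varphi$ is constant, for we can then rescale $\vartheta$.

Choose smooth Hermitian metrics on $\omega_X$ and $\omega_Y$. They define smooth positive measures on $X$ and $Y$, given on $U$ and $V$ by
$$
\mu_X=\frac{|\nu_U\wedge\overline\nu_U|}{\|\nu_U\|^2},\qquad\mu_Y=\frac{|\nu_V\wedge\overline\nu_V|}{\|\nu_V\|^2}.
$$
Since $W$ is compact, the norm of $\vartheta$ is bounded. So there is a constant $c_1$ such that
$$
\frac{|\varphi(s)|^2}{\|\nu_U(x)\|^2}\leq\frac{c_1}{\|\nu_V(y)\|^2}\qquad\text{for all }s\in S,\ x\in U_s,\ y\in V_s.
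$$
We also have $\int_{U_s}|\eta_A\wedge\overline\eta_A|=\deg\psi\cdot\int_{V_s}|\eta_B\wedge\overline\eta_B|$. Integrating along the fibres and then over $S$, we obtain
$$
\int_U|u^*\varphi|^2\,\mu_X\leq c_1\deg\psi\int_V\mu_Y<\infty.
$$
A square integrable rational function on a smooth variety has no pole. Since $X$ is projective, $u^*\varphi$ is constant.
\end{proof}

\subsection{Torsors over a $p$-adic field}\label{numlocal}
In this paragraph $K$ is a finite extension of $\QQ_p$, and $A$ and $B$ denote abelian varieties over $K$. An element of $\wh A(K)=\Ext^1_K(A,\Gm)$ defines a boundary map $H^1(K,A)\rightarrow H^2(K,\Gm)=\QQ/\ZZ$. Tate's duality theorem \cite[Corollary I.3.4]{Milne06} says that this identifies $H^1(K,A)$ with the Pontryagin dual of $\wh A(K)$. For an invariant form $\eta$ of top degree, put $\vol(A,\eta)=\int_{A(K)}|\eta|$.

\begin{lem}\mbox{}
\begin{enumerate}
\item Let $M$ and $N$ be torsors under $A$ and $B$, and assume that there is an invertible Fourier--Mukai kernel on $M\times_KN$. Then $M(K)\neq\emptyset$ if and only if $N(K)\neq\emptyset$.
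\item Let $\lambda:A\rightarrow\wh A$ be a polarization of degree prime to $p$, and let $\eta$ be an invariant form of top degree on $\wh A$. Then $\vol(A,\lambda^*\eta)=\vol(\wh A,\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Assume that $M(K)\neq\emptyset$, and let $\beta$ be a $K$-point of $\Pic^0N=\wh B$. Under Rouquier's isomorphism, $(\id,\beta)$ corresponds to a $K$-point $(\gamma,\alpha)$ of $\Aut^0M\times\Pic^0M$. Since $M$ has a rational point, $\alpha$ is represented by a line bundle on $M$. The autoequivalence attached to $(\gamma,\alpha)$ thus has a kernel defined over $K$.

Conjugating this kernel by the given one yields a complex on $N\times_KN$. Over $\overline K$ it becomes the line bundle $\beta$ placed on the diagonal. Being a line bundle on the diagonal can be checked after a field extension. Hence $\beta$ is represented by a line bundle $L$ on $N$.

Consider the group of automorphisms of $L$ which cover a translation of $N$. It is an extension of $B$ by $\Gm$, whose class is $\beta$ up to sign. The complement of the zero section in $L$ is a torsor under this group, and it lifts $N$. So the boundary of $[N]\in H^1(K,B)$ with respect to $\beta$ vanishes. This holds for every $\beta\in\wh B(K)$, and Tate duality gives $[N]=0$. The converse follows by symmetry.

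(2) This is a standard consequence of duality, and an argument of the same kind is used in \cite{GWZ20}. Let $G=\ker\lambda$, and let $e$ be the index of $\lambda(A(K))$ in $\wh A(K)$. By change of variables,
$$
\frac{\vol(A,\lambda^*\eta)}{\#G(K)}=\frac{\vol(\wh A,\eta)}{e}.
$$
The isogeny $\lambda$ is its own dual. By Tate duality, the kernel of the map $H^1(K,A)\rightarrow H^1(K,\wh A)$ therefore has order $e$, and the long exact sequence gives $\#H^1(K,G)=e^2$. The group $G$ is its own Cartier dual and has order prime to $p$. Local duality and the Euler characteristic formula \cite[I.2.3 and I.2.8]{Milne06} give
$$
\#H^1(K,G)=\#H^0(K,G)\cdot\#H^2(K,G)=(\#G(K))^2.
$$
Hence $e=\#G(K)$.
\end{proof}

\subsection{Counting points}\label{numcount}
Let $a$ and $b$ be as in theorem \ref{thmB}, where $T$ may be a point. Choose a finitely generated subring $R\subset\CC$ over which $a$, $b$ and all the data of \S\S\ref{numkernel} and \ref{numforms} are defined. We use the same letters for the models. After enlarging and localizing $R$ we may assume the following.
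\begin{itemize}
\item The ring $R$ is smooth over $\ZZ$, and $c$, $\deg\lambda_A$, $\deg\lambda_B$ are units in $R$.
\item The schemes $X$ and $Y$ are smooth and projective over $R$ with geometrically connected fibres, in which $U$ and $V$ are dense.
\item The schemes $W$ and $T$ are projective over $R$, and $S$ is smooth over $R$.
\item The torsor structures, the invertibility of $Q$, the isomorphisms $\rho$ and $\vartheta$, and the relations between the chosen generating forms all hold over $R$. So does the equality $a\pi_X=b\pi_Y$ on $U\times_SV$.
\end{itemize}

\begin{lem}
For every homomorphism from $R$ to a finite field $k$ and every $t\in T(k)$, the fibres $a^{-1}(t)$ and $b^{-1}(t)$ have the same number of $k$-points.
\end{lem}

\begin{proof}
Let $K$ be the unramified extension of $\QQ_p$ with residue field $k$. Since $R$ is smooth, the homomorphism lifts to $R\rightarrow\cO_K$, and we make this base change.

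The integral models define norms $\|\cdot\|$ on the fibres of $\omega_X$ and $\omega_Y$ at $\overline K$-points. Weil's measure on $X(K)=X(\cO_K)$ gives mass $(\#k)^{-n}$ to each fibre of the reduction map to $X(k)$. It restricts to $|\nu_U|/\|\nu_U\|$ on $U(K)$, and the complement of $U(K)$ has measure zero (see \cite[\S2]{Batyrev99}). The same holds for $Y$.

Let $s\in S(K)$, $x\in U_s(\overline K)$ and $y\in V_s(\overline K)$. Since $W$ is proper, $(x,y)$ extends to an integral point of $W$. As $\vartheta$ is an isomorphism on the integral model, we get
$$
\|\nu_U(x)\|=\|\nu_V(y)\|.
$$
The points $x$ and $y$ can be chosen independently, so this common value depends only on $s$. Call it $h(s)$. In the same way, $a(x)=b(y)$ depends only on $s$. Let $S_t\subset S(K)$ be the set where this point reduces to $t$. Integration along the fibres of the smooth morphism $u$ gives
$$
\frac{\#a^{-1}(t)(k)}{(\#k)^n}=\int_{S_t}\frac{1}{h(s)}\Bigl(\int_{U_s(K)}|\eta_A|\Bigr)|\sigma|.
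$$
The same formula holds for $b$, with $V_s$ and $\eta_B$ in place of $U_s$ and $\eta_A$.

It remains to compare the inner integrals. Apply the first part of the lemma of \S\ref{numlocal} to $Q_s$. Either both integrals are zero, or they are equal to $\vol(A_s,\eta_A)$ and $\vol(B_s,\eta_B)$. The second part of that lemma, together with \eqref{eqc} and $|c|=1$, gives
\begin{align*}
\vol(A_s,\eta_A)^2&=\vol(A_s\times\wh A_s,\eta_A\wedge\eta_{\wh A})\\
&=\vol(B_s\times\wh B_s,\eta_B\wedge\eta_{\wh B})=\vol(B_s,\eta_B)^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[End of the proof of theorem \ref{thmB}]
Take for $T$ a point. The lemma gives $\#X(k)=\#Y(k)$ for every homomorphism from $R$ to a finite field $k$. By a theorem of Katz \cite[Theorem 6.1.2]{Katz08}, two complex varieties admitting models with this property have the same Hodge--Deligne polynomial. Since $X$ and $Y$ are smooth and projective, their Hodge numbers agree.

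For general $T$, fix a prime $\ell$ and invert it in $R$. For a finite residue field $k$ of $R$, the complexes $\bR a_*\overline\QQ_\ell$ and $\bR b_*\overline\QQ_\ell$ on $T_k$ are pure of weight zero. By the lemma, they have the same trace function over every finite extension of $k$. They therefore have the same class in the Grothendieck group \cite[Th\'eor\`eme 1.1.2]{Laumon87}.

Their $i$-th perverse cohomology sheaves are pure of weight $i$, so for each $i$ these sheaves have the same simple constituents with the same multiplicities. Over $\overline k$, both complexes are direct sums of shifted simple perverse sheaves \cite[5.3.8 and 5.4.5]{BBD82}. Hence they are isomorphic over $\overline k$. For a suitable choice of $k$, the comparison of \cite[\S6.1]{BBD82} carries this isomorphism to $T(\CC)$.
\end{proof}

\section{Some remarks}

\subsection{Fibrations and twisted de~Rham complexes}\label{numcors}\mbox{}

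\begin{proof}[Proof of corollary \ref{numcorfib}]
The morphism $a$ is constant on each $Z^y$. A general class $F$ is thus contained in a general fibre of $a$. That fibre is an abelian variety with trivial normal bundle, so $\omega_X$ is trivial on it. Hence $\omega_F$ is trivial, and $F$ is an abelian variety by the lemma of \S\ref{numfib}. Theorem \ref{thmB} applies.
\end{proof}

\begin{proof}[Proof of corollary \ref{numcorLG}]
The function $f$ is projective. By the theorem of Barannikov and Kontsevich, in the form proved by Sabbah \cite{Sabbah99}, the $i$-th hypercohomology spaces of the two complexes on $X_0$ both have dimension
$$
\sum_{z\in\CC}\dim\bH^{i-1}\bigl(f^{-1}(z),\phi_{f-z}\CC\bigr),
$$
where $\phi$ denotes vanishing cycles. Vanishing cycles commute with proper direct images, so this number depends only on $\bR f_*\CC$. The same holds for $g$, and $\bR f_*\CC\simeq\bR g_*\CC$ by theorem \ref{thmB}.
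\end{proof}

\subsection{The remaining cases}\label{numleft}
Suppose that $H^0(X,\omega_X^{\otimes m})\neq0$ for some $m\neq0$. By the lemma of \S\ref{numsupp}, the general class of any equivalence then has torsion canonical bundle. If such an $X$ is a counterexample to the conjecture, theorem \ref{thmB} shows that a dense open subset of $X$ has a smooth projective fibration whose fibres have torsion canonical bundle and are not abelian varieties. The base may be a point. Our method gives nothing, for instance, for an equivalence between simply connected Calabi--Yau varieties whose kernel has full support.

\subsection{Some questions}\mbox{}\par
(1) Let $M$ and $N$ be derived equivalent smooth projective varieties with trivial canonical bundle over a $p$-adic field. Do $M(K)$ and $N(K)$ have the same volume for corresponding forms of top degree? The restriction to local fields matters: the first part of the lemma of \S\ref{numlocal} is false over $\QQ$, by \cite{AAFH21}.

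(2) If $\Phi$ is of abelian type, are the rational Hodge structures of $X$ and $Y$ isomorphic, as Orlov's conjecture predicts?

\end{document}
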